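\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, bm}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{thm}[defin]{Theorem}
\newtheorem{lem}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cor}[defin]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[defin]{Remark}

\newcommand{\cFut}{\check{\mathrm{F}}\mathrm{ut}}
\newcommand{\cmu}{\bm{\check{\mu}}}
\newcommand{\DHm}{\mathrm{DH}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\lct}{\mathrm{lct}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\triv}{v_{\mathrm{triv}}}
\newcommand{\En}{\mathbf{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
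\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dv}{div}

\title[Optimal degeneration for $\mu$-entropy]{Optimal degeneration for $\mu$-entropy and $\mu$K-stability of polarized Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an algebraic Hamilton--Tian theorem for polarizations which need not be anticanonical.
Let $X$ be a klt Fano variety of dimension $n$, and let $L$ be ample with $aL \le -K_X < (1+\frac1n) aL$ for a rational $a > 0$.
We show that Inoue's $\mu$-entropy with parameter $\lambda = 2\pi a$ is maximized by a unique finitely generated valuation, whose central fibre is a $\mu$K-semistable variety of Fano type.
This fibre degenerates further to a unique $\mu$K-polystable variety, which is uniformly $\mu$K-stable.
For smooth $X$, it follows that $c_1 (L)$ contains a $\mu$-cscK metric if and only if $(X, L)$ is $\mu$K-polystable.

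The proof has two ingredients.
One is a criterion which derives finite generation from strict monotonicity of a functional on filtrations.
The other is an extension theorem for sections on a special degeneration, which takes the place of geodesic convexity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Every Fano variety has a canonical degeneration toward a K\"ahler--Ricci soliton.
Its first step is the valuation which minimizes
\begin{equation}
\label{H}
A_X (v) + \log \int_{\mathbb{R}} e^{-t} \, \DHm_{(X, -K_X)} (v).
\end{equation}
The minimizer is unique and finitely generated, and its central fibre has a unique polystable degeneration \cite{HL, BLXZ}.
For smooth $X$, these two steps give the limit of the K\"ahler--Ricci flow \cite{CSW, DS}.

Inoue's $\mu$-cscK metrics \cite{Ino1} extend both K\"ahler--Ricci solitons and cscK metrics to arbitrary polarizations.
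In \cite{Ino2} he constructed the $\mu$-character, whose derivative is the $\mu$-Futaki invariant, and proved that $\mu$-cscK manifolds are $\mu$K-semistable.
The value of this character on the central fibre of a filtration is the $\mu$-entropy of \cite{Ino3}, his proposed substitute for (\ref{H}).
The basic problem is whether it has a unique finitely generated maximizer, so that it singles out a degeneration of $(X, L)$.

We solve this problem on an explicit open cone of polarizations of every Fano variety.
There are two main theorems: the existence, uniqueness and finite generation of the optimal degeneration (Theorem A), and the existence and uniqueness of the subsequent polystable degeneration (Theorem B).

\subsection{Backgrounds and key ingredients}

\subsubsection{Convention on spaces and filtrations}

We work over $\mathbb{C}$.
Let $X$ be a normal projective variety of dimension $n$ and $L$ an ample $\mathbb{Q}$-line bundle.
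Put $R = \bigoplus_m R_m$ with $R_m = H^0 (X, mL)$.
The degrees $m$ are always sufficiently divisible.
A \textit{log Fano pair} is a klt pair $(X, Y)$ with $Y$ an effective $\mathbb{Q}$-divisor and $-(K_X + Y)$ ample.
In this case $X$ is \textit{of Fano type}.

Filtrations of $R$ are decreasing, multiplicative and linearly bounded.
We view a filtration as the function $F (s) = \max \{ a ~|~ s \in F^a R_m \}$, and put $(F + c) (s) = F (s) + cm$.
A valuation $v$ is identified with the filtration $s \mapsto v (s)$.

We call $F$ \textit{finitely generated} if $\gr_F R$ is so.
Its \textit{central fibre} $(X_F, L_F) = \operatorname{Proj} \gr_F R$ then carries a torus $T_F$, generated by the vector $\xi_F$ which defines the grading.
Ample test configurations correspond to finitely generated filtrations with integer values.
All test configurations below are ample.

For a torus $T$ acting on $X$ and $\xi \in \ft$, we write $\wt_\xi$ for the $T$-invariant valuation with value $\langle \chi, \xi \rangle$ on functions of weight $\chi$.

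\subsubsection{$\mu$-entropy and $\mu$K-stability}

We use the equivariant intersections of \cite{Ino2} with $\hbar = 1$.
For a polarized scheme with a torus action and Duistermaat--Heckman measure $\DHm$, we have
\begin{gather}
(e^L; \xi) = \int e^{-\langle x, \xi \rangle} \DHm, \qquad
(L. e^L; \xi) = \int (n - \langle x, \xi \rangle) e^{-\langle x, \xi \rangle} \DHm, \notag \\
\label{RR}
\sum_\chi \dim R_{m, \chi} \, e^{-\langle \chi, \xi \rangle/m} = (e^L; \xi) m^n - \tfrac12 (\kappa_X. e^L; \xi) m^{n-1} + O (m^{n-2}).
\end{gather}
Here $\kappa_X$ is the equivariant canonical class, which is $K_X$ for normal $X$.
The $\mu$-character is
\[ \cmu^\lambda (X, L; \xi) = \frac{((2\pi \kappa_X + \lambda L). e^L; \xi)}{(e^L; \xi)} - \lambda \log (e^L; \xi). \]
The \textit{$\mu$-entropy} of a finitely generated filtration is $\cmu^\lambda (F) := \cmu^\lambda (X_F, L_F; \xi_F)$.
It is unchanged under $F \mapsto F + c$.
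For a $T$-equivariant test configuration with generator $\eta$, Theorem B of \cite{Ino2} gives
\begin{equation}
\label{Fut}
\cFut^\lambda_\xi (\cX, \cL) = - \frac{d}{d\tau} \Big|_{\tau = 0} \cmu^\lambda (\cX_0, \cL_0; \xi + \tau \eta).
\end{equation}

The variety $(X, L)$ is \textit{$\mu^\lambda_\xi$K-semistable} with respect to $T$ if (\ref{Fut}) is always nonnegative.
It is \textit{$\mu^\lambda_\xi$K-polystable} if, in addition, the only normal test configurations with zero invariant are products.
It is \textit{uniformly $\mu^\lambda_\xi$K-stable} if there is $\epsilon > 0$ with
\[ \cFut^\lambda_\xi (\cX, \cL) \ge \epsilon \| F \|_T, \qquad \| F \|_T := \inf_{\eta \in \ft, \, c \in \mathbb{R}} \int |t - \langle x, \eta \rangle - c| \, \DHm_X (F), \]
where $F$ is the filtration of $(\cX, \cL)$ and $\DHm_X (F)$ is its Duistermaat--Heckman measure on $\ft^\vee \times \mathbb{R}$.
This norm is equivalent to the reduced $J$-functional \cite[Section 7]{BHJ}.
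In each case normal test configurations suffice \cite{Ino2}.

\subsubsection{Earlier work}

Inoue proved that a finitely generated maximizer of $\cmu^\lambda$, if one exists, has $\mu$K-semistable central fibre \cite{Ino3}.
The theorems of Han--Li \cite{HL} and Blum--Liu--Xu--Zhuang \cite{BLXZ}, and their extension by Wang \cite{Wang}, concern the anticanonical polarization of a log Fano pair.
They rest on convexity along geodesics of filtrations and, for finite generation, on the theorem of Liu--Xu--Zhuang \cite{LXZ}.
We use the latter theorem too.

For general polarizations, the existence of weighted cscK metrics is now characterized by strengthened forms of stability, due to Boucksom--Jonsson \cite{BoJ} and Trusiani \cite{Tru}.
Polystability alone is not enough in general, by a recent example of Liu (see \cite{TZ}).
It is enough for cscK surfaces in a controlled cone \cite{NC}.
The use of a positive class $-K_X - aL$ to bound the Futaki invariant from below goes back to Dervan \cite{Der}.

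\subsubsection{Key ingredient: finite generation from monotonicity}

Scale $L$ so that $\lambda = 2\pi$, and write $L = -(K_X + Y)$.
For a finitely generated quasi-monomial valuation we will obtain
\[ - \frac{1}{2\pi} \cmu^{2\pi} (v) = A_{X, Y} (v) + \log Z (v) + \frac{Z_Y (v)}{Z (v)}, \]
where $Z$ and $Z_Y$ are the integrals of $e^{-t}$ against the Duistermaat--Heckman measures of $X$ and $Y$.
The first two terms are (\ref{H}) for the pair $(X, Y)$, and the last is new.
The function $\log Z + Z_Y/Z$ increases with both variables as long as $Z_Y < Z$.
Our numerical hypothesis is used to ensure this inequality.
Theorem \ref{criterion} shows that such strict monotonicity already forces a minimizing valuation to be finitely generated.

\subsubsection{Key ingredient: extension of sections}

Restriction to $Y$ does not preserve geodesics of filtrations, so the usual proof of uniqueness does not apply.
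We instead degenerate one valuation along another.
This may increase $Z_Y$, while it decreases the log canonical slope.
Theorem \ref{comparison} shows that the decrease always pays for the increase.
Its proof is an algebraic version of the $L^{2/q}$ extension argument of Berndtsson--P\u{a}un \cite{BP}.

\subsection{Main results}

Let $X$ be a klt Fano variety, $L$ an ample $\mathbb{Q}$-line bundle and $a > 0$ a rational number.
Put $\lambda = 2\pi a$ and assume that
\begin{equation}
\label{P}
\tag{P}
-K_X - aL \ \text{ is nef} \qquad \text{and} \qquad K_X + \Big( 1 + \frac1n \Big) aL \ \text{ is ample.}
\end{equation}
The classes $L$ satisfying (\ref{P}) for some $a$ form an open cone containing $-K_X$.
No stability or symmetry of $X$ is assumed.

\subsubsection{The optimal degeneration}

\begin{thmA}
Under (\ref{P}), there is a unique finitely generated valuation $v$ which maximizes $\cmu^\lambda$ among all finitely generated filtrations of $(X, L)$.
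It has the following properties.
\begin{enumerate}
\item It is quasi-monomial and $\Aut (X, L)$-invariant, and $X_v$ is a normal variety of Fano type.
\item Every maximizer $F$ is equivalent to a translate of $v$: we have $F \le v + c$ for some $c$, and both sides have the same Duistermaat--Heckman measure.
\item The central fibre $(X_v, L_v)$ is $\mu^\lambda_{\xi_v}$K-semistable with respect to $T_v$.
\item For a torus $T \subset \Aut (X, L)$ and $\xi \in \ft$, the variety $(X, L)$ is $\mu^\lambda_\xi$K-semistable if and only if $v = \wt_\xi$.
In particular there is at most one such $\xi$.
\end{enumerate}
\end{thmA}

For $L = -K_X$ and $a = 1$, the valuation $v$ is the minimizer of (\ref{H}).

\subsubsection{The polystable degeneration and $\mu$-cscK metrics}

\begin{thmB}
In the setting of Theorem A, put $\xi = \xi_v$.
\begin{enumerate}
\item There is a normal $T_v$-equivariant test configuration of $(X_v, L_v)$ with $\cFut^\lambda_\xi = 0$ whose central fibre $(X_\infty, L_\infty)$ is $\mu^\lambda_\xi$K-polystable with respect to a maximal torus containing $T_v$.
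\item Such a central fibre is unique up to $T_v$-equivariant isomorphism.
It is of Fano type, and it is uniformly $\mu^\lambda_\xi$K-stable with respect to the maximal torus.
\end{enumerate}
\end{thmB}

Together with \cite{Tru}, the proofs give the Yau--Tian--Donaldson correspondence in its non-uniform form.

\begin{cor}
\label{YTD}
Assume (\ref{P}) with $X$ smooth.
Let $T \subset \Aut (X, L)$ be a maximal torus and $\xi \in \ft$.
Then $c_1 (L)$ contains a $T_{\mathrm{cpt}}$-invariant $\mu^\lambda_\xi$-cscK metric if and only if $(X, L)$ is $\mu^\lambda_\xi$K-polystable with respect to $T$.
It suffices to check test configurations whose central fibre is a normal variety of Fano type.
\end{cor}

\begin{rem}
Apart from Theorem A (4), both theorems also hold when $aL = -(K_X + Y)$ for a K-semistable log Fano pair $(X, Y)$ with $n (Y. L^{\cdot n-1}) < a (L^{\cdot n})$.
Here $X$ need not be Fano; see Proposition \ref{admissible}.

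Some restriction is necessary.
On $\mathbb{P}^1$ with $\lambda \gg 0$, the trivial valuation is not a maximizer \cite{Ino1}, and no other valuation is invariant.
We do not claim that the constant $1 + \frac1n$ is optimal.

We also do not construct a metric on a singular $X_\infty$, which we do not know to be $\mathbb{Q}$-Gorenstein.
For the passage from uniform stability to metrics on klt varieties, see \cite[Appendix A]{FHX}.
\end{rem}

\section{Preliminaries on filtrations}

\subsection{Notations and conventions}

The scaling rule of \cite{Ino2} gives $\cmu^{2\pi a} (X, L; \xi) = a \cmu^{2\pi} (X, aL; \xi/a) + \mathrm{const}$.
We therefore assume $a = 1$, omit $\lambda$, and minimize
\[ W := - \frac{1}{2\pi} \cmu^{2\pi} = \log (e^L) - \frac{((\kappa + L). e^L)}{(e^L)}. \]

Unless stated otherwise, $(X, Y = \sum_j y_j Y_j)$ is a log Fano pair, $L = -(K_X + Y)$, and $A = A_{X, Y}$ is the log discrepancy.
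We fix a torus $T \subset \Aut (X, Y)$, possibly trivial, with its canonical lift to $L$.

Let $\Val$ be the set of valuations with $A (v) < \infty$.
It contains the trivial valuation $\triv$, which we count as divisorial.
Put $t_{\max} (v) = \sup_{m, \, 0 \neq s \in R_m} v (s)/m$.
Since the $\alpha$-invariant is positive, we have $t_{\max} (v) \le C A (v)$.

\subsubsection*{$\bullet$ Duistermaat--Heckman measures}

Let $V$ be $X$ or one of the $Y_j$, and let $d = \dim V$.
A filtration $F$ induces the quotient filtration on the homogeneous coordinate ring $R (V)$.
Eigen-coordinates at a fixed point of an equivariant resolution of $V$ give an Okounkov body $P_V$, together with an affine weight map $x: P_V \to \ft^\vee$.
Let $g_{F, V}$ be the concave transform of the quotient filtration \cite{BC}.
It is monotone in $F$.
For $T$-invariant $F$, with weights $\chi_i$ and jumping numbers $a_i$ on $R_m (V)$, we put
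\[ \DHm_V (F) := (x, g_{F, V})_* \Leb = \lim_{m \to \infty} m^{-d} \sum_i \delta_{(\chi_i/m, \, a_i/m)} \]
and $\DHm_Y (F) := \sum_j y_j \DHm_{Y_j} (F)$.
The following quantities do not involve $T$:
\[ Z (F) = \int e^{-t} \DHm_X (F), \qquad Z_Y (F) = \int e^{-t} \DHm_Y (F), \qquad r (F) = \frac{Z_Y (F)}{Z (F)}. \]
We write $S (F)$ for the average of $g_F := g_{F, X}$ over $P_X$.
For $v \in \Val$ and $0 < \epsilon \le 1$, we have
\begin{equation}
\label{mass}
\Leb \{ g_v \le \epsilon t_{\max} (v) \}, \ \ \Leb \{ g_v \ge (1 - \epsilon) t_{\max} (v) \} \ \ge \ \epsilon^n \Leb (P_X).
\end{equation}
For the first bound, multiply $R_{\epsilon m}$ by a section which does not vanish at the centre of $v$.
The second follows from concavity and $g_v \ge 0$.

\subsubsection*{$\bullet$ Log canonical slope}

For a valuation $w$, let $\varphi_F (w)$ be the least $c$ with $F \le w + c$.
Put
\[ \ell (F) := \inf_{w \in \Val} (A (w) + \varphi_F (w)). \]
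Clearly $\ell (v) \le A (v)$.
This is the log canonical slope of \cite{XZ}, and the following facts about it are standard.
Let $I^{(t)}_m$ be the base ideal of $F^{mt} R_m$.

\begin{lem}
\label{slope}
\begin{enumerate}
\item $\ell (F) = \sup \{ t ~|~ \lct (X, Y; I^{(t)}_\bullet) \ge 1 \}$.
\item If $F$ is $T$-invariant, a $T$-invariant valuation attains $\ell (F)$.
For a test configuration it can be chosen divisorial.
\item Let $\ini_T F$ be the $T$-invariant filtration of initial terms for a lexicographic order on weights.
Then $S (\ini_T F) = S (F)$ and $\ell (\ini_T F) \le \ell (F)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $A (w) + \varphi_F (w) < t$, then $w (I^{(t)}_\bullet) > A (w)$, so the threshold is less than $1$.
Conversely, suppose $t < \ell (F) \le \varphi_F (\triv)$ and $w (I^{(t)}_\bullet) > A (w)$.
The function $u \mapsto w (I^{(u)}_\bullet)$ is convex and vanishes for $u \ll 0$, so it has a supporting line of slope $k > 0$ at $t$.
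This gives $\varphi_F (w/k) \le t - w (I^{(t)}_\bullet)/k$, and hence $\ell (F) < t$, a contradiction.

(2) The function $A + \varphi_F$ is lower semicontinuous on the compact Berkovich space, so it has a minimizer $w \in \Val$.
Put $w^T (s) = \min_\chi w (s_\chi)$.
This is the restriction, along the action map $T \times X \to X$, of the Gauss extension of $w$.
That map is isomorphic to the projection, so $A (w^T) \le A (w)$.
Invariance of $F$ gives $\varphi_F (w^T) \le \varphi_F (w)$.

Suppose $F$ is generated by eigensections $s_i$ with rational values.
Retraction to the cone complex of an equivariant log resolution of $Y + \sum \dv (s_i)$ preserves $\varphi_F$ and does not increase $A$.
On this complex $A + \varphi_F$ is proper and rational piecewise linear, so it has a rational minimizer.

(3) The jumping numbers are unchanged, and each $(\ini_T F)^a R_m$ is a limit of $T$-translates of $F^a R_m$.
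Apply (1) and the semicontinuity of log canonical thresholds.
\end{proof}

\subsubsection*{$\bullet$ Perturbation of finitely generated filtrations}

The next lemma comes from perturbing the weights of a finite set of generators, together with the Gr\"obner identity $\ini_{\xi + \epsilon \eta} = \ini_\eta \ini_\xi$.
See \cite[Section 2]{LX}, \cite[Section 3]{LWX} and \cite[Section 2]{Ino3}.

\begin{lem}
\label{perturb}
Let $F$ be a $T$-invariant finitely generated filtration.
\begin{enumerate}
\item Each $\xi'$ near $\xi_F$ in the Lie algebra of $T_F$ is the grading vector of a $T$-invariant filtration $F'$ with the same graded ring, and $|F' - F| \le C |\xi' - \xi_F| m$ on $R_m$.
Finitely many given initial ideals, and the initial forms in finitely many given degrees, are unchanged when $\xi'$ is close enough.
If $F$ is a quasi-monomial valuation, then $F'$ is a nearby valuation in the same cone.
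\item Let $X'$ be the central fibre of a test configuration of $X_F$ which is equivariant for $T$ and $T_F$, and let $\eta$ be its generator.
For small $\epsilon > 0$, some $T$-invariant filtration of $R$ has central fibre $X'$ and grading vector $\xi_F + \epsilon \eta$.
\end{enumerate}
\end{lem}

When $\xi'$ is rational, we call $F'$ a \textit{rational perturbation}.
It is a positive multiple of a test configuration.

\subsubsection*{$\bullet$ Special valuations}

A quasi-monomial valuation $v$ is \textit{special} if it is finitely generated and $(X_v, Y_v)$ is klt, where $Y_v$ is the limit cycle of $Y$.
Then $(X_v, Y_v)$ is log Fano with $L_v = -(K_{X_v} + Y_v)$, and $\DHm_Y (v)$ is the Duistermaat--Heckman measure of $Y_v$ with its grading.
A \textit{$\mathbb{Q}$-complement} is an effective divisor $\Gamma \sim_{\mathbb{Q}} L$ such that $(X, Y + \Gamma)$ is lc.

\begin{thm}[{\cite[Theorem 4.2]{LXZ}}]
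\label{LXZ}
Let $v$ be monomial on a log smooth model $(X', E)$ of $(X, Y)$.
Suppose that $v$ is an lc place of a $\mathbb{Q}$-complement whose strict transform dominates an effective ample $\mathbb{Q}$-divisor containing no stratum of $E$.
Then $v$ is special.
\end{thm}

\subsection{Key observations on valuations}

The three lemmas here exploit the equality $v (ss') = v (s) + v (s')$.

\begin{lem}
\label{gap}
Let $v$ be a valuation and $F \ge v$ a filtration.
For $0 \neq s \in R_k$, we have
\[ F (s) - v (s) \le (n+1) k \, (S (F) - S (v)). \]
In particular, $S (F) = S (v)$ implies $F = v$.
\end{lem}

\begin{proof}
Choose a basis of $R_m$ compatible with $v$ and with the flag $s^j R_{m - jk}$.
For a basis vector $e = s^j u$ with $j$ maximal, we have
\[ F (e) \ge j F (s) + v (u) = v (e) + j (F (s) - v (s)). \]
The sum of these $j$ is $\sum_{j \ge 1} \dim R_{m - jk} \sim m \dim R_m / (k (n+1))$.
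The sum of the jumping numbers of $F$ is at least $\sum_e F (e)$, and the claim follows.
\end{proof}

\begin{lem}
\label{rigid}
Let $v_0, v_1 \in \Val$ and $c \in \mathbb{R}$.
Suppose that for each $\epsilon > 0$ there are subspaces $U_m \subset R_m$ of codimension $o (m^n)$ on which $|v_1 - v_0 - cm| \le \epsilon m$.
Then $v_0 = v_1$.
\end{lem}

\begin{proof}
For $0 \neq s \in R_k$ and large $j$, the space $s^j U_{jk}$ meets $U_{2jk}$ nontrivially.
Hence $|v_1 (s) - v_0 (s) - ck| \le 3 \epsilon k$ for every $\epsilon$.
Thus $v_0$ and $v_1$ agree on ratios of sections.
\end{proof}

\begin{lem}
\label{additive}
Let $I \subset R$ be a nonzero $T$-invariant homogeneous ideal with divisorial cycle $qY$, and let $v \in \Val$ be $T$-invariant.
Then the measures $m^{1-n} \sum_i \delta_{(\chi_i/m, a_i/m)}$ of the quotient filtration on $R_m/I_m$ converge to $q \DHm_Y (v)$.
\end{lem}

\begin{proof}
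Take an equivariant prime filtration of $R/I$.
Its steps have the form $I' \subset I' + fR$ with $(I' : f) = \mathfrak{p}$ prime, and the measures add over the steps.
Primes of height at least two are negligible.
The ideal of $Y_j$ occurs $q y_j$ times.

Consider one of the latter steps.
Since $R_{\mathfrak{p}}$ is a discrete valuation ring, there is an eigensection $h \notin \mathfrak{p}$ with $h I' \subset f \mathfrak{p} \subset I'$.
Let $\bar{v}$ be the quotient filtration on $R/\mathfrak{p}$.
For $u \in I'$ we can write $h (fs + u) = f (hs + p)$ with $p \in \mathfrak{p}$.
Therefore
\[ \bar{v} (s) \le \max_{u \in I'} v (fs + u) \le v (f) + \bar{v} (hs). \]
Multiplication by $h$ is injective on $R/\mathfrak{p}$, with cokernel of dimension $o (m^{n-1})$.
So this step contributes $\DHm_{Y_j} (v)$ in the limit.
\end{proof}

\subsection{Intersection formula for the $\mu$-entropy}
\label{section: formula}

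In this subsection $(X, Y)$ need not be klt.

Let $(\cX, \cL)$ be a normal $T$-equivariant test configuration with filtration $F$ and central fibre $\sum_E b_E E$.
Each $E$ gives a divisorial valuation $v_E$ and a number $\varphi_E$, and $F = \lfloor \min_E (v_E + \varphi_E) \rfloor$ by \cite{BHJ}.
For $\zeta = (\xi, \tau) \in \ft \times \mathbb{R}$, let $Z (\zeta)$ and $Z_Y (\zeta)$ be the integrals of $e^{-\langle x, \xi \rangle - \tau t}$ against $\DHm_X (F)$ and $\DHm_Y (F)$.
Put
\[ r (\zeta) = \frac{Z_Y (\zeta)}{Z (\zeta)}, \qquad p_E (\zeta) = \frac{b_E (e^{\cL|_E}; \zeta)}{Z (\zeta)}, \qquad d_E = A (v_E) + \varphi_E + 1 - \frac{1}{b_E}. \]
The numbers $p_E (\zeta)$ are positive and sum to $1$.

\begin{prop}
\label{formula}
We have $W (\cX_0; \zeta) = \log Z (\zeta) + r (\zeta) + \tau \sum_E p_E (\zeta) d_E$.
\end{prop}

\begin{proof}
Let $\cY$ be the closure of $Y \times \mathbb{G}_m$.
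By \cite[Proposition 4.11]{BHJ}, we have an equality of equivariant classes
\[ K_{\cX/\mathbb{A}^1} + \cL = - \cY + \sum_E b_E d_E E. \]
Intersect with $e^{\cL}$ relative to $\mathbb{A}^1$ and restrict to the origin.
By the base change property in \cite{Ino2}, the left side gives $((\kappa_{\cX_0} + \cL_0). e^{\cL_0}; \zeta)$, and $\cY$ gives $Z_Y (\zeta)$.
A vertical prime divisor $E$ gives $-\tau (e^{\cL|_E}; \zeta)$, since the origin has equivariant class $-\tau$.
To check this sign, note that adding $c \cX_0$ to $\cL$ multiplies $Z (\zeta)$ by $e^{-c\tau}$.
\end{proof}

For $\tau = 0$ we get $W (X; \xi) = \log Z (\xi) + r (\xi)$.
For any $T$-invariant filtration $F$, define a measure of total mass one and its mean by
\[ \nu_F := \frac{e^{-\langle x, \xi \rangle}}{Z (\xi)} \Big( (1 - r (\xi)) \DHm_X (F) + \DHm_Y (F) \Big), \qquad \En_\xi (F) := \int t \, d\nu_F. \]
For a $T$-invariant valuation put $\beta_\xi (w) := A (w) - \En_\xi (w)$.
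Differentiating Proposition \ref{formula} gives
\begin{equation}
\label{dW}
\frac{1}{2\pi} \cFut_\xi (\cX, \cL) = \sum_E p_E (\xi) d_E - \En_\xi (F), \qquad
d_\xi W (\eta) = - \int \langle x, \eta \rangle \, d\nu_F \quad (\eta \in \ft).
\end{equation}
For a $T$-invariant finitely generated quasi-monomial valuation $w$, we obtain
\begin{equation}
\label{Wv}
W (w) = A (w) + \log Z (w) + r (w), \qquad \frac{d}{d\tau} \Big|_{\tau = 0} W (X_w; \xi + \tau \xi_w) = \beta_\xi (w).
\end{equation}
Indeed, for divisorial $w$ the central fibre is integral, and the general case follows by rational perturbation.

If $r (\xi) < 1$, there is $c_\xi > 0$ such that
\begin{equation}
\label{monotone}
\En_\xi (F) - \En_\xi (G) \ge c_\xi (S (F) - S (G)) \qquad \text{for $T$-invariant } G \le F.
\end{equation}

\begin{lem}
\label{Jensen}
Suppose $r (\xi) < 1$ and $d_\xi W = 0$ on $\ft$.
For $T$-invariant filtrations $G \le F$, we have
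\[ \En_\xi (F) + \log Z (G) + \frac{Z_Y (F)}{Z (G)} \ge W (X; \xi). \]
If equality holds, then $t - \langle x, \xi \rangle$ is constant $\DHm_X (G)$-almost everywhere.
\end{lem}

\begin{proof}
Put $b = \log (Z (G)/Z (\xi))$ and $u = t + b - \langle x, \xi \rangle$.
By (\ref{dW}), we have $\En_\xi (F) + b = \int u \, d\nu_F$.
Replacing $\DHm_X (F)$ by $\DHm_X (G)$ does not increase this integral.
Now use $u \ge 1 - e^{-u}$, which is strict for $u \neq 0$.
The part over $X$ is then at least $0$, and the part over $Y$ is at least $r (\xi) - Z_Y (F)/Z (G)$.
\end{proof}

\section{Optimal degeneration for $\mu$-entropy}

\subsection{Existence and finite generation}

\subsubsection{Reduction to valuations}

Put
\[ \Psi (F) := \min_{u \ge Z (F)} \Big( \log u + \frac{Z_Y (F)}{u} \Big) = \log Z (F) + \rho (r (F)), \]
where $\rho (r) = r$ for $r \le 1$ and $\rho (r) = 1 + \log r$ for $r \ge 1$.
This is nondecreasing in $Z$ and in $Z_Y$.
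Hence $\Psi$ is nonincreasing in $F$, and $\Psi (F + c) = \Psi (F) - c$.
For $v \in \Val$, we put
\[ h (v) := A (v) + \Psi (v). \]

\begin{prop}
\label{lower}
Let $F$ be finitely generated and let $w$ attain $\ell (F)$.
Then
\[ W (F) \ge \ell (F) + \Psi (F) \ge h (w). \]
\end{prop}

\begin{proof}
The second inequality follows from $F \le w + \varphi_F (w)$.
Both sides of the first are continuous under the perturbation of Lemma \ref{perturb}.
So we may assume that $F$ is $\tau > 0$ times a test configuration $\cX$.

Let $\nu: \cX^\nu \to \cX$ be the normalization.
It changes the filtration by an amount bounded independently of $m$, so it preserves $\ell$ and $\Psi$.
The class $\kappa_{\cX} - \nu_* \kappa_{\cX^\nu}$ is an effective vertical cycle \cite{Ino2}.
By the computation for vertical divisors in Proposition \ref{formula}, normalization does not increase $W$.

For normal $\cX$, apply Proposition \ref{formula} with $\tau d_E \ge \ell (F)$ and $r \ge \rho (r)$.
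\end{proof}

\begin{defin}
The log Fano pair $(X, Y)$ is \textit{admissible} if $r (v) < 1$ for every $v \in \Val$ with $h (v) \le h (\triv)$.
\end{defin}

Taking $\epsilon = (1 + t_{\max} (v))^{-1}$ in (\ref{mass}), we get
\begin{equation}
\label{proper}
h (v) \ge A (v) - n \log (1 + t_{\max} (v)) + \log \Leb (P_X) - 1.
\end{equation}
So $A$ is bounded on each sublevel set of $h$.

\begin{lem}
\label{ratio}
Suppose $Y$ is $\mathbb{Q}$-Cartier and $cL - Y$ is ample for a rational $c > 0$.
Then $r (v) \le nc + v (Y)$.
Here $(X, Y)$ need not be klt.
\end{lem}

\begin{proof}
Take $q$ sufficiently divisible and put $k = qc$.
Let $I$ be the ideal of $qY$.
Choose $s \in I_k$ such that $\dv (s) - qY$ does not contain the centre of $v$, and put $b = v (s) = q v (Y)$.
Let $u_m$ and $u'_m$ be the sums $\sum_i e^{-a_i/m}$ for $R_m$ and $R_m/I_m$.
Since $s R_{m-k} \subset I_m$ and $v \ge 0$, we have
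\[ u'_m \le u_m - e^{-b/m} u_{m-k} \le u_m - u_{m-k} + \frac{b}{m} u_{m-k}. \]
We have $u_m/m^n \to Z (v)$, and $u'_m/m^{n-1} \to q Z_Y (v)$ by Lemma \ref{additive}.
Summing over the multiples of $k$ gives $q Z_Y (v) \le (nk + b) Z (v)$.
\end{proof}

\begin{prop}
\label{admissible}
\begin{enumerate}
\item Under (\ref{P}) with $a = 1$, there is an admissible pair $(X, Y)$ with $L \sim_{\mathbb{Q}} -(K_X + Y)$.
\item A K-semistable log Fano pair with $n (Y. L^{\cdot n-1}) < (L^{\cdot n})$ is admissible.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The nef class $\theta = -K_X - L$ is semiample because $X$ is Fano.
By (\ref{P}), the class $cL - \theta$ is ample for some rational $c < 1/n$.
For a sufficiently divisible $q \ge 2$, let $qY$ be a general member of $|q \theta|$.
Then $(X, qY)$ is lc, so $v (Y) \le A_X (v)/q$ and $A \ge A_X/2$.

The number $h (\triv)$ does not depend on $q$.
By (\ref{proper}), there is $C_0$ independent of $q$ such that $h (v) \le h (\triv)$ implies $A_X (v) \le C_0$.
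For such $v$, Lemma \ref{ratio} gives $r (v) \le nc + C_0/q$.
This is less than $1$ for large $q$.

(2) K-semistability gives $A (v) \ge S (v)$.
By Jensen's inequality, $A (v) + \log Z (v) \ge \log Z (\triv)$.
So $h (v) \le h (\triv)$ implies $\rho (r (v)) \le r (\triv) < 1$.
\end{proof}

\subsubsection{A criterion for special valuations}

\begin{thm}
\label{criterion}
Let $v \in \Val$.
Suppose that for every $C$ there is $c > 0$ such that
\begin{equation}
\label{strict}
\ell (F) - A (v) \ge c \, (S (F) - S (v))
\end{equation}
for all filtrations with $v \le F \le \triv + C$.
Then $v$ is special.
\end{thm}

\begin{proof}
We may assume that $v$ is nontrivial.
Let $\mathfrak{a}_\bullet$ be its sequence of valuation ideals.
By Xu's theorem \cite{Xu}, some quasi-monomial valuation $w$ computes $\lct (X, Y; \mathfrak{a}_\bullet)$.
Normalize it by $w (\mathfrak{a}_\bullet) = 1$.
Then $w \ge v$ and $\ell (w) \le A (w) \le A (v)$.
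By (\ref{strict}) and Lemma \ref{gap}, we get $w = v$.
So $v$ is quasi-monomial.

Fix $0 \neq s \in R_k$ and put $D = \dv (s)/k$.
We claim that for small rational $\alpha > 0$ and all $w \in \Val$,
\begin{equation}
\label{slack}
A (w) + \varphi_v (w) - A (v) \ge \alpha \big( w (D) + \varphi_v (w) - v (D) \big).
\end{equation}
Put $F = w + \varphi_v (w) \ge v$, and note that $0 \le \varphi_v (w) \le t_{\max} (v)$.
The left side of (\ref{slack}) is at least $\ell (F) - A (v)$.
The bracket on the right equals $(F (s) - v (s))/k \ge 0$.

If $A (w) \le 2 A (v) + 1$, then $F$ is uniformly bounded, and (\ref{slack}) follows from (\ref{strict}) and Lemma \ref{gap}.
Otherwise the left side is at least $(A (w) + 1)/2$, while the bracket is at most $C A (w) + t_{\max} (v)$.
This proves the claim.

Decrease $\alpha$ so that $(X, Y + \alpha D)$ is log Fano.
Its polarization is $(1 - \alpha) L$, and (\ref{slack}) reads
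\[ A_{X, Y + \alpha D} (w) + (1 - \alpha) \varphi_v (w) \ge A_{X, Y + \alpha D} (v). \]
This says that $\ell (v) = A (v)$ for the new pair.
By Lemma \ref{complement}, $v$ is an lc place of a $\mathbb{Q}$-complement $\Gamma \ge \alpha D$ of $(X, Y)$.

Finally, take a log smooth model on which $v$ is monomial and a general very ample divisor on it.
Choose $s$ to vanish on the image of this divisor.
Then Theorem \ref{LXZ} applies.
\end{proof}

\begin{cor}
\label{existence}
If $(X, Y)$ is admissible, then $h$ attains its minimum on $\Val$.
Every minimizer $v$ is special, satisfies $W (v) = h (v)$, and minimizes $W$ among finitely generated filtrations.
\end{cor}

\begin{proof}
A minimizer $v$ exists by (\ref{proper}) and Lemma \ref{compact}, and it has $r (v) < 1$.
Every filtration satisfies $\ell (F) + \Psi (F) \ge \min h$, so
\[ \ell (F) - A (v) \ge \Psi (v) - \Psi (F). \]
Let $v \le F \le \triv + C$.
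Replacing $Z_Y (F)$ by $Z_Y (v)$ can only increase $\Psi (F)$.
With $Z_Y$ fixed in this way, $\Psi$ is a nondecreasing $C^1$ function of $\log Z$, with derivative $1 - r (v) > 0$ at $\log Z (v)$.
Since $0 \le g_v \le g_F \le C$, we obtain
\[ \Psi (v) - \Psi (F) \ge c' (\log Z (v) - \log Z (F)) \ge c \, (S (F) - S (v)). \]
So $v$ is special by Theorem \ref{criterion}.
The remaining claims follow from (\ref{Wv}) and Proposition \ref{lower}.
\end{proof}

\subsection{Comparison with the central fibre}

\subsubsection{Semistable triples}

\begin{defin}
A triple $(X, Y, T)$ is \textit{semistable at $\xi \in \ft$} if $r (\xi) < 1$ and $(X, L)$ is $\mu_\xi$K-semistable with respect to $T$.
\end{defin}

For such a triple, product configurations show that $d_\xi W = 0$ on $\ft$.

\begin{prop}
\label{Ding}
For a semistable triple, every $T$-invariant filtration satisfies $\ell (F) \ge \En_\xi (F)$.
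In particular $\beta_\xi \ge 0$.
\end{prop}

\begin{proof}
The test configurations generated by $\lfloor F \rfloor$ on $R_m$ lie below $F$.
Their concave transforms converge to those of $F$, on $X$ and on each $Y_j$ \cite{BC}.
So we may assume that $F$ is a test configuration.

Let $w$ be a $T$-invariant divisorial valuation attaining $\ell (F)$.
From $F \le w + \varphi_F (w)$ we get $\ell (w) = A (w)$.
Thus $w$ is finitely generated by Lemma \ref{complement}, and semistability gives $\beta_\xi (w) \ge 0$ by (\ref{Wv}).
Therefore
\[ \ell (F) = A (w) + \varphi_F (w) \ge \En_\xi (w + \varphi_F (w)) \ge \En_\xi (F). \qedhere \]
\end{proof}

\subsubsection{Extension of sections}
\label{section: extension}

Let $v_0, v_1 \in \Val$ be $T$-invariant.
Suppose that $v_0$ is special, with central fibre $(X_0, Y_0)$ and graded ring $R' = \gr_{v_0} R$.
Write $\ini (s) \in R'$ for the initial form of $s$.
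The valuation $v_1$ induces a filtration $G$ of $R'$, invariant under $T$ and $T_{v_0}$, with
\[ G (\bar{s}) = \max \{ v_1 (s) ~|~ \ini (s) = \bar{s} \} \]
for homogeneous $\bar{s}$.
A basis compatible with both valuations shows that the joint distribution of the grading and $G$ on $R'_m$ is that of $(v_0, v_1)$ on $R_m$.
Put
\[ \delta := A (v_1) - \ell (G), \]
where $\ell (G)$ is computed on $(X_0, Y_0)$.
Fix $q \ge 1$ such that $qY$ is integral, and let $I \subset R$ be the ideal of $qY$.

\begin{lem}
\label{extension}
Every nonzero homogeneous $\bar{s} \in \ini (I)$ is the initial form of some $s' \in I$ with $v_1 (s') \ge G (\bar{s}) - q \delta$.
\end{lem}

\begin{proof}
Let $\bar{s}$ have degree $m$.
Choose lifts $s \in R_m$ and $s' \in I_m$ of $\bar{s}$, each with $v_1$ as large as possible.
Then $v_1 (s) = G (\bar{s})$.

Fix $t < \ell (G)$ and a rational $\epsilon \in (0, 1)$.
By Lemma \ref{slope}, for large $k$ and general $\bar{\gamma} \in G^{kt} R'_k$, the pair $(X_0, Y_0 + \frac{1 - \epsilon}{k} \dv \bar{\gamma})$ is klt.
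Write $\bar{\gamma} = \sum_i \ini (\gamma_i)$ with $v_1 (\gamma_i) \ge kt$.

Take a rational perturbation of $v_0$ with the same central fibre, the same $\ini (I)$, and the same initial forms in degrees $m$ and $k$.
After scaling it is an integer valued valuation $v'$.
It gives a test configuration $(\cX, \cY, \cL)$ over $\operatorname{Spec} \mathbb{C} [z]$ with $K_{\cX} + \cY \sim_{\mathbb{Q}} - \cL$.
A section $u$ extends to the section $\tilde{u} = z^{-v' (u)} u$, which restricts to $\ini (u)$ on $X_0$.
Consider
\[ B := \cY + \Big( 1 - \frac1q \Big) \dv \tilde{s}' + \frac1q \dv \tilde{s} + \frac{1 - \epsilon}{k} \dv \sum_i \tilde{\gamma}_i. \]

We have $B|_{X_0} = Y_0 + \dv \bar{s} + \frac{1 - \epsilon}{k} \dv \bar{\gamma}$.
Hence the multiplier ideal $\cJ (X_0, B|_{X_0})$ is $\mathcal{O} (- \dv \bar{s})$.
We use the adjoint ideal sequence
\[ 0 \to \cJ (\cX, X_0 + B) \to \mathrm{adj}_{X_0} (\cX, B) \to \cJ (X_0, B|_{X_0}) \to 0. \]
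The class $m \cL - (K_{\cX} + X_0 + B) \sim_{\mathbb{Q}} \epsilon \cL$ is ample.
By Nadel vanishing, $\bar{s}$ extends to a section $\sigma = \sum_j z^{-j} \sigma_j$ of $m \cL$ which lies in $\cJ (\cX, B)$ away from $X_0$.

Since $s' \in I$, we have $B \ge \cY + (q - 1) \cY = q \cY$.
So every $\sigma_j$ belongs to $I$.
The Gauss extension of $v_1$ to $X \times \mathbb{G}_m$ has log discrepancy $A (v_1)$.
Applying it to $\sigma \in \cJ (\cX, B)$ gives
\[ \min_j v_1 (\sigma_j) \ge \Big( 1 - \frac1q \Big) v_1 (s') + \frac1q v_1 (s) + (1 - \epsilon) t - A (v_1). \]
One of the $\sigma_j$ has initial form $\bar{s}$.
By the choice of $s'$, the left side is therefore at most $v_1 (s')$.
It follows that $v_1 (s') \ge v_1 (s) - q (A (v_1) - (1 - \epsilon) t)$.
Now let $\epsilon \to 0$ and $t \to \ell (G)$.
\end{proof}

By Lemma \ref{slope}, we can choose a valuation $u$ on $X_0$ which attains $\ell (G)$ and is invariant under $T$ and $T_{v_0}$.
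Put $F := u + \varphi_G (u) \ge G$.

\begin{thm}
\label{comparison}
For every $C^1$ function $f (x, t)$ which is nondecreasing in $t$, we have
\[ \int f \, \DHm_{Y_0} (F) \ge \int f \, \DHm_Y (v_1) - \delta \int \partial_t f \, \DHm_X (v_1). \]
In particular,
\begin{equation}
\label{exp}
Z_{Y_0} (F) \le Z_Y (v_1) + \delta Z (v_1),
\end{equation}
and for $\xi \in \ft$ with $r (\xi) < 1$,
\begin{equation}
\label{linear}
\beta_\xi (v_1) \ge \beta_\xi (u) + c_\xi (S (F) - S (G)).
\end{equation}
\end{thm}

\begin{proof}
For a filtered $T$-module in degree $m$, put $N = \sum_i f (\chi_i/m, a_i/m)$.
This is additive in exact sequences and monotone in the filtration.
Let $J = \ini (I)$, whose divisorial cycle is $q Y_0$.
Lemma \ref{extension} gives
\[ N (J_m, G) \le N (I_m, v_1) + q \delta m^{n-1} \int \partial_t f \, \DHm_X (v_1) + o (m^{n-1}). \]
Since $N (R'_m, G) = N (R_m, v_1)$ and $F \ge G$, we get
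\[ N (R'_m/J_m, F) \ge N (R_m/I_m, v_1) - q \delta m^{n-1} \int \partial_t f \, \DHm_X (v_1) - o (m^{n-1}). \]
Apply Lemma \ref{additive} to $u$ and to $v_1$, and divide by $q m^{n-1}$.
This proves the first claim.

For (\ref{exp}), take $f = -e^{-t}$.
For (\ref{linear}), take $f = t e^{-\langle x, \xi \rangle}/Z (\xi)$ and use $\DHm_{X_0} (G) = \DHm_X (v_1)$.
This gives $\En_\xi (F) \ge \En_\xi (v_1) - \delta + c_\xi (S (F) - S (G))$.
It remains to note that $\beta_\xi (u) = A (v_1) - \delta - \En_\xi (F)$.
\end{proof}

\subsubsection{Proof of Theorem A}

\begin{proof}[Proof of Theorem A]
Fix an admissible pair $(X, Y)$ by Proposition \ref{admissible}.
Let $v_0$ be a minimizer of $h$, as in Corollary \ref{existence}.
It is special, so it is quasi-monomial and its central fibre $(X_0, Y_0)$ is log Fano.
Put $\xi = \xi_{v_0}$.

\textit{Semistability.}
Consider a $T_{v_0}$-equivariant test configuration of $X_0$, with central fibre $X'$ and generator $\eta$.
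Since $v_0$ minimizes $W$, Lemma \ref{perturb} gives
\[ W (X'; \xi + \epsilon \eta) \ge W (v_0) = W (X'; \xi) \]
for small $\epsilon > 0$.
Thus $\cFut_\xi \ge 0$, which is (3).
This is the argument of \cite{Ino3}.
As $r (\xi) = r (v_0) < 1$, the triple $(X_0, Y_0, T_{v_0})$ is semistable.

\textit{Uniqueness.}
Let $v_1$ be another minimizer of $h$, and use the notation of section \ref{section: extension} with $T$ trivial.
Proposition \ref{Ding} on $X_0$ gives $\beta_\xi (u) \ge 0$, that is, $A (v_1) - \delta \ge \En_\xi (F)$.
We also have $Z (G) = Z (v_1)$.
By (\ref{exp}) and Lemma \ref{Jensen},
\begin{align*}
h (v_1) &= (A (v_1) - \delta) + \log Z (v_1) + (r (v_1) + \delta) \\
&\ge \En_\xi (F) + \log Z (G) + \frac{Z_{Y_0} (F)}{Z (G)} \ \ge \ W (X_0; \xi) = h (v_0).
\end{align*}
So equality holds in Lemma \ref{Jensen}.
This means that, on a basis compatible with both valuations, the distribution of $(v_1 - v_0)/m$ tends to a Dirac mass.
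Lemma \ref{rigid} gives $v_1 = v_0 =: v$.

Now let $F'$ be any finitely generated minimizer of $W$.
Equality holds throughout Proposition \ref{lower}.
Hence $v$ attains $\ell (F')$, and $\Psi (F') = \Psi (v + c)$ for $c = \varphi_{F'} (v)$.
Since $F' \le v + c$ and $r (v) < 1$, this forces $Z (F') = Z (v + c)$.
Thus $g_{F'} = g_v + c$, which is (2).
If $F'$ is itself a valuation, Lemma \ref{gap} gives $F' = v + c$, and so $F' = v$.
Consequently $v$ is independent of $Y$ and is $\Aut (X, L)$-invariant.
This completes (1).

\textit{Characterization of semistability.}
If $v = \wt_\xi$, then $X_v = X$ and (3) applies.
Conversely, suppose that $(X, L)$ is $\mu_\xi$K-semistable with respect to $T$.
A multiple of $-K_X - L$ is generated by eigensections.
So there is a $T$-invariant effective divisor $Y^* \sim_{\mathbb{Q}} -K_X - L$ with $\wt_\xi (Y^*) = 0$.
For this boundary, Lemma \ref{ratio} gives $r (\xi) < 1$.

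We apply section \ref{section: formula} to $(X, Y^*)$.
The valuation $v$ is $T$-invariant, and so are its rational perturbations $v'$.
Semistability gives $\beta_\xi (v') \ge 0$, and hence $\beta_\xi (v) \ge 0$.
By (\ref{Wv}) and Lemma \ref{Jensen} with $F = G = v$, we get $W (v) \ge W (X; \xi)$.
So $\wt_\xi$ also minimizes $W$, and it equals $v$.
\end{proof}

\subsection{$\mu$K-polystable degeneration}

In this subsection $(X, Y, T)$ is semistable at $\xi$.
We follow the scheme of Li--Wang--Xu \cite{LWX}, using Theorem \ref{comparison} to construct common degenerations.

\subsubsection{Null valuations}

We call a $T$-invariant $w \in \Val$ \textit{null} if $\beta_\xi (w) = 0$.

\begin{lem}
\label{null}
\begin{enumerate}
\item A null valuation $w$ is special, and its rational perturbations are null.
The triple $(X_w, Y_w, \langle T, T_w \rangle)$ is semistable at $\xi$.
\item Every normal $T$-equivariant test configuration with $\cFut_\xi = 0$ is a translate of a null valuation.
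\item The triple $(X, Y, T_1)$ is semistable for every subtorus $T_1 \subset T$ whose Lie algebra contains $\xi$.
\item For every torus $T' \subset \Aut (X, L)$ containing $T$, there is a semistable triple $(X, Y', T')$ with the same polarization.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $F \ge w$, then $\ini_T F \ge w$.
Lemma \ref{slope}, Proposition \ref{Ding} and (\ref{monotone}) give
\[ \ell (F) \ge \En_\xi (\ini_T F) \ge A (w) + c_\xi (S (F) - S (w)). \]
So $w$ is special by Theorem \ref{criterion}.

Consider the linear form $d_\xi W$ of $X_w$ on the Lie algebra of $T_w$.
By (\ref{Wv}), it is nonnegative near $\xi_w$ and zero at $\xi_w$.
Hence it vanishes, and every rational perturbation $w'$ is null.

Given an equivariant test configuration of $X_w$ with generator $\eta$, apply Lemma \ref{perturb} (2) to $w'$ with $\epsilon$ rational.
We obtain a multiple of a test configuration of $X$, with grading vector $\xi_{w'} + \epsilon \eta$.
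Semistability of $X$ gives $d_\xi W (\eta) \ge 0$.
The number $r (\xi)$ is unchanged by the degeneration.

(2) By (\ref{dW}) and (\ref{monotone}), every normal test configuration satisfies
\begin{equation}
\label{split}
\frac{\cFut_\xi}{2\pi} \ge \sum_E p_E \Big( \beta_\xi (v_E) + c_\xi \big( S (v_E + \varphi_E) - S (F) \big) + 1 - \frac{1}{b_E} \Big).
\end{equation}
If the left side is zero, then $b_E = 1$, each $v_E$ is null, and each $v_E + \varphi_E$ has the same concave transform as $F$.
By Lemma \ref{rigid}, all the $v_E$ coincide, and so $F = v_E + \varphi_E$.

(3) Apply (\ref{linear}) to the torus $T_1$, with $v_0 = \wt_\eta$ for a generic $\eta \in \ft$.
Here $(X_0, Y_0) = (X, Y)$ and $u$ is $T$-invariant.
So $\beta_\xi (v_1) \ge 0$ for every $T_1$-invariant $v_1$, and (\ref{split}) gives semistability.

(4) Let $\eta$ be a cocharacter of $T'$.
The product configurations of $\pm \eta$ have opposite invariants, so both invariants vanish.
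By (2), $\wt_\eta$ is null.
By (1), it gives a semistable triple on $(X, L)$ with torus $\langle T, \eta \rangle$.
Repeat this for a basis of cocharacters.
\end{proof}

We call the triple \textit{closed} if every null valuation has the form $\wt_\eta$ with $\eta \in \ft$.

\begin{prop}
\label{uniform}
A semistable triple is closed if and only if $T$ is a maximal torus of $\Aut (X, L)$ and $(X, L)$ is $\mu_\xi$K-polystable with respect to $T$.
In this case $(X, L)$ is uniformly $\mu_\xi$K-stable with respect to $T$.
\end{prop}

\begin{proof}
For a closed triple, the proof of Lemma \ref{null} (4) shows that $T$ is maximal, and Lemma \ref{null} (2) gives polystability.
Conversely, polystability for a maximal torus shows that the rational perturbations of a null valuation have the form $\wt_\eta$.
So does their limit.

Suppose now that uniform stability fails.
Then there are normal test configurations $F_i$ with $\| F_i \|_T > 0$ and $\cFut_\xi (F_i) = o (\| F_i \|_T)$.
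By (\ref{split}), we can choose $v_i = v_E$ such that both $\beta_\xi (v_i)$ and $\| g_{v_i} + \varphi_E - g_{F_i} \|_{L^1}$ are $o (\| F_i \|_T)$.
After rescaling, we have $\| v_i \|_T = 1$ and $\beta_\xi (v_i) \to 0$.

The twist $w_\eta$ of a $T$-invariant valuation $w$ by $\eta \in \ft$ satisfies
\[ w_\eta (s) = w (s) + \langle \chi, \eta \rangle + m (A (w_\eta) - A (w)) \]
for $s \in R_m$ of weight $\chi$ \cite{Li, XZ}.
Since $d_\xi W = 0$ on $\ft$, twisting preserves $\beta_\xi$.
So we may assume $\int |t - c_i| \, \DHm_X (v_i) = 1$ for some $c_i$.
Then (\ref{mass}) with $\epsilon = 1/4$ bounds $t_{\max} (v_i)$.
It follows that $A (v_i) \le t_{\max} (v_i) + \beta_\xi (v_i)$ is bounded.

Lemma \ref{compact} now gives a $T$-invariant valuation $w$ with $\beta_\xi (w) \le 0$ and $\| w \|_T = 1$.
It is null and not of the form $\wt_\eta$.
So the triple is not closed.
\end{proof}

\subsubsection{Common degeneration}

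\begin{prop}
\label{common}
Let $w_1, w_2$ be integer valued null valuations.
Then there are integer valued null valuations $u_i$ of the triples $(X_{w_i}, Y_{w_i}, \langle T, T_{w_i} \rangle)$ whose polarized central fibres are $T$-equivariantly isomorphic.
\end{prop}

\begin{proof}
Apply section \ref{section: extension} to $v_0 = w_1$ and $v_1 = w_2$.
By (\ref{linear}), the valuation $u_1 := u$ is null and $S (F) = S (G)$.
In particular $F$ is finitely generated.

The filtrations $F$ and $w_2$ have the same Duistermaat--Heckman measure on $\ft^\vee \times \mathbb{R}$.
On both central fibres, $d_\xi W$ vanishes on the grading vector.
Differentiate (\ref{RR}) in that direction.
We see that the sums $\sum_i a_i e^{-\langle \chi_i, \xi \rangle/m}$ for $F$ and for $w_2$ have the same coefficients of $m^{n+1}$ and $m^n$.
Now $G$ has the same weights and jumping numbers as $w_2$, and $F \ge G$.
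So an eigenbasis $(e_i)$ of $R'_m$ compatible with $F$ and $G$ satisfies
\[ \sum_i (F (e_i) - G (e_i)) = o (m^n). \]

The values of $G$ are integers.
Thus, for every $\epsilon > 0$, all but $o (m^n)$ jumping numbers of $F$ lie within $\epsilon$ of $\mathbb{Z}$.
Multiplication by a section $s$ shifts these numbers by exactly $F (s)$, so $F (s) \in \mathbb{Z}$.
Hence $u_1$ is integer valued, and $F (e_i) = G (e_i)$ for all but $o (m^n)$ indices.
It follows that the natural ring homomorphism
\[ \gr_G \gr_{w_1} R \to Q_1 := \gr_F \gr_{w_1} R \]
has kernel and cokernel of dimension $o (m^n)$ in degree $m$.

The source is the bigraded ring of the pair $(w_1, w_2)$, which is symmetric in the two valuations.
Exchanging them gives $u_2$ and a similar homomorphism to a ring $Q_2$.
Both kernels are prime ideals of growth $o (m^n)$.
A nonzero homogeneous ideal in either image has growth of order $m^n$, so the two kernels coincide.
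Thus $Q_1$ and $Q_2$ contain a common $T$-stable graded subring $Q$ of codimension $o (m^n)$.

Let $0 \neq s \in Q_1$ be homogeneous.
The space $s Q_m$ meets $Q$ nontrivially for large $m$, where $Q_m$ is the degree $m$ part of $Q$.
So $s$ defines a rational section on the normal variety $\operatorname{Proj} Q_2$.
Suppose it has a pole along a prime divisor.
For a large constant $C$, every nonzero element of $s^{Cm} Q_m$ then has a pole there.
But this space meets $Q$ nontrivially for large $m$, by dimension count.
This contradiction shows that $s \in Q_2$.
By symmetry, $Q_1 = Q_2$.
\end{proof}

\subsubsection{Proof of Theorem B}

\begin{proof}[Proof of Theorem B]
(1) Start from the semistable triple $(X_v, Y_v, T_v)$.
If it is not closed, choose a null valuation $w$ which is not of the form $\wt_\eta$, and pass to its central fibre by Lemma \ref{null} (1).
The torus then has strictly larger dimension.
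Otherwise $w$ would be an affine function of the weight on eigensections, and so of the form $\wt_\eta$.

After at most $n$ steps we reach a closed triple, which is polystable by Proposition \ref{uniform}.
By Lemma \ref{perturb}, the steps combine into a single $T_v$-equivariant test configuration.
It is normal because its central fibre is.
Its $\mu$-Futaki invariant is zero because $d_\xi W$ vanishes on the final torus.

(2) Put $T = T_v$.
Write $X' \rightsquigarrow X''$ if $X''$ is the central fibre of a normal $T$-equivariant test configuration of $X'$ with $\cFut_\xi = 0$.
Let $X_v \rightsquigarrow X_\infty$, where $X_\infty$ is polystable for a maximal torus $T_\infty \supset T$.
By Lemma \ref{null} and Proposition \ref{uniform}, it underlies a closed triple $(X_\infty, Y_\infty, T_\infty)$.
So it is of Fano type and uniformly stable.

We claim that $X_\infty \rightsquigarrow X'$ implies $X' \cong X_\infty$.
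Let $\eta_1, \ldots, \eta_k$ be cocharacters which generate $T_\infty$ together with $T$.
By Lemma \ref{null}, $X'$ is the central fibre of an integer valued null valuation $u_0$ of $(X_\infty, Y_\infty, T)$.
Apply Proposition \ref{common} successively to the pairs $(\wt_{\eta_j}, u_{j-1})$.
We obtain null valuations $u_j$ on $X_\infty$, invariant under $\langle T, \eta_1, \ldots, \eta_j \rangle$, with $(X_\infty)_{u_{j-1}} \rightsquigarrow (X_\infty)_{u_j}$.
The last one has the form $\wt_\eta$, so
\[ X_\infty \rightsquigarrow X' \rightsquigarrow \dotsb \rightsquigarrow X_\infty. \]
Under each arrow, the dimension of the centralizer of $T$ in the automorphism group increases strictly unless the two varieties are $T$-equivariantly isomorphic.
Indeed, boundary orbits in the $T$-fixed Hilbert scheme have smaller dimension.
This proves the claim.

By Proposition \ref{common}, any two choices of $X_\infty$ have a common degeneration $X'$.
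By the claim, both are isomorphic to $X'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{YTD}]
We use \cite[Theorem C]{Tru}.
For a polarized manifold, a maximal torus $T$, and positive weights of which the first is log-concave, it says that a weighted extremal metric exists if and only if the manifold is $T$-uniformly weighted relatively K-stable.

Take both weights equal to $e^{-\langle x, \xi \rangle}$.
Either side of the corollary implies that $\cFut_\xi$ vanishes on $\ft$.
The weighted extremal metrics are then the $\mu_\xi$-cscK metrics, and the relative weighted Futaki invariant is a positive multiple of $\cFut_\xi$ \cite{Ino2}.
So existence is equivalent to uniform $\mu_\xi$K-stability.

Either side also implies semistability.
Thus $v = \wt_\xi$ by Theorem A (4), and Lemma \ref{null} (4) gives a semistable triple $(X, Y, T)$.
Polystability implies uniform stability by Proposition \ref{uniform}.
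Conversely, under uniform stability a divisorial null valuation $w$ has $\| w \|_T = 0$.
Then $w \le \wt_\eta + c$ with equal concave transforms, so $w = \wt_\eta$ by Lemma \ref{gap}.
This gives polystability by Lemma \ref{null} (2).

In deriving $v = \wt_\xi$ and the closedness of the triple, the stability hypothesis was applied only to products and to special valuations.
This proves the last assertion.
\end{proof}

\section{Appendix: Generic limits and complements}

We collect two variants of known results, with proofs in the form used above.

\subsection{Generic limit of valuations}

The following adapts the argument of Blum--Jonsson \cite{BlJ} so that it also controls the restrictions to the $Y_j$.

\begin{lem}
\label{compact}
Let $v_i \in \Val$ be $T$-invariant with $A (v_i)$ bounded.
After passing to a subsequence, there is a $T$-invariant $v \in \Val$ such that $A (v) \le \lim A (v_i)$ and $g_{v_i, V} \to g_{v, V}$ in $L^1 (P_V)$, for $V = X$ and each $V = Y_j$.
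\end{lem}

\begin{proof}
\textit{The limit valuation.}
The pair, the torus, the data defining the Okounkov bodies, and a log resolution $\pi: X' \to X$ are defined over a countable algebraically closed field $k_0$.
Take limits along a nonprincipal ultrafilter.
The corresponding ultrapower $\Bbbk$ of $\mathbb{C}$ is isomorphic to $\mathbb{C}$ over $k_0$, so it suffices to construct $v$ on $X_\Bbbk$.

A section $s \in R_m \otimes \Bbbk$ is represented by a sequence $s_i \in R_m$.
Put $v (s) = \lim v_i (s_i)$.
Since $t_{\max} (v_i)$ is bounded, this defines a $T$-invariant valuation.

The number $A (v)$ is the supremum of $\sum_E v (E) A (E)$ over log smooth models of the pair.
Each model over $\Bbbk$ is represented by a sequence of models with the same discrepancies.
Hence $A (v) \le \lim A (v_i)$.

The concave functions $g_{v_i, V}$ are uniformly bounded, so they have a concave limit $g$ in $L^1$.
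The transform $g_{v, V}$ is the concave envelope of the normalized jumping numbers, placed at their points of $P_V$.
Each of these numbers is the limit of the corresponding one for $v_i$.
Thus $g_{v, V} \le g$.

\textit{The reverse inequality.}
Let $\vol_V (w; t)$ be the volume of the restriction to $V$ of the graded linear series $\{ s \in R_m ~|~ w (s) \ge mt \}$.
It lies between $d! \, \Leb \{ g_{w, V} > t \}$ and $d! \, \Leb \{ g_{w, V} \ge t \}$.
For a subspace $U \subset R_m$, let $\deg_V U$ be the $d$-dimensional degree of the image of $V$ under $|U|$.
This is a constructible function on the Grassmannian.

Let $\cJ_m$ be the $m$-th asymptotic multiplier ideal on $X'$ of the above series, for $w = v_i$.
Since $A_{X'} \le CA$, we have $v_i (\cJ_m) \ge mt - C'$ for a uniform $C'$.
We use two facts from \cite[Section 11.2]{Laz}.
First, the base ideal of the series in degree $ml$ lies in $\cJ_m^l$.
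Second, there is a fixed very ample divisor $H$ such that $\cJ_m \otimes \mathcal{O} (m \pi^* L + H)$ is globally generated.
Enlarging $H$, we may assume that its sections define a birational map on the strict transform of $V$ whenever $\vol_V (v_i; t) > 0$.

Fix $b$ and a section of $b \pi^* L - H$ which does not vanish identically on these strict transforms.
Multiplying by this section, we obtain
\[ m^d \vol_V (v_i; t) \le \deg_V U_i, \qquad U_i := \{ s \in R_{m+b} ~|~ v_i (s) \ge mt - C' \}. \]
On the subspace $U \subset R_{m+b} \otimes \Bbbk$ represented by $(U_i)$, we have $v \ge mt - C'$.
Constructibility gives $\deg_V U = \lim \deg_V U_i$.
Therefore
\[ m^d \lim \vol_V (v_i; t) \le (m+b)^d \, \vol_V \Big( v; \frac{mt - C'}{m + b} \Big). \]
Letting $m \to \infty$ gives $\Leb \{ g > t \} \le \Leb \{ g_{v, V} \ge t \}$ for all $t$.
Hence $g = g_{v, V}$ almost everywhere.
Finally, choose a subsequence which realizes these finitely many limits.
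\end{proof}

\subsection{Lc places of complements}

The argument below is that of \cite[Section 3]{LXZ}; compare \cite[Theorem 2.13]{Wang}.

\begin{lem}
\label{complement}
Let $v$ be a quasi-monomial valuation on a log Fano pair $(X, Y)$ with $\ell (v) = A (v)$.
Then $v$ is an lc place of a $\mathbb{Q}$-complement.
If $v$ is divisorial, it is finitely generated.
\end{lem}

\begin{proof}
We may assume that $v$ is nontrivial.
By Lemma \ref{slope} (1), there are effective divisors $\Gamma_i \sim_{\mathbb{Q}} (1 - \epsilon_i) L$ such that $(X, Y + \Gamma_i)$ is log Fano and $A_i := A_{X, Y + \Gamma_i}$ satisfies $A_i (v) \to 0$.

Let $v$ lie in the interior of a cone of a log resolution of $(X, Y)$.
On this cone the functions $A_i$ are convex and homogeneous, and $0 \le A_i \le A$.
So they are uniformly Lipschitz on a conical neighbourhood of $v$.

By Diophantine approximation, for any $\epsilon > 0$ there are lattice points $e_j$ and integers $q_j \ge 1$ with $|e_j - q_j v| < \epsilon$, such that $v$ lies in the cone spanned by the $e_j$.
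Let $E_j$ be the corresponding prime divisors.
Then $A_i (E_j) \le q_j A_i (v) + C \epsilon$.
Given a large integer $M$, we can thus arrange $A_i (E_j) \le 1/M$ for all $j$, choosing first $\epsilon$ and then $i$.

By \cite{BCHM}, there is a model of Fano type which extracts exactly the exceptional $E_j$.
On it, let $B$ be the strict transform of $Y$ with the coefficient of each $E_j$ replaced by $1 - 1/M$.
This pair has a $\mathbb{Q}$-complement.
Run a $-(K + B)$-minimal model program and apply Birkar's boundedness of complements \cite[Theorem 1.7]{Bir}.
We obtain an lc boundary $B^+ \ge B$ with $N (K + B^+) \sim 0$, where $N$ depends only on $n$ and the coefficients of $Y$.

If $M > N$, each $E_j$ has coefficient $1$ in $B^+$.
Pushing forward gives a $\mathbb{Q}$-complement $\Gamma$ of $(X, Y)$.
The function $A_{X, Y + \Gamma}$ is convex and nonnegative on the cone and vanishes at each $e_j$.
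So it vanishes at $v$.
A divisorial lc place of a $\mathbb{Q}$-complement is finitely generated by \cite{BCHM}, as it is a divisor on a model of Fano type.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[BP]{BP} B. Berndtsson, M. P\u{a}un, \textit{Bergman kernels and subadjunction}, arXiv:1002.4145.

\bibitem[Bir]{Bir} C. Birkar, \textit{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \textit{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BlJ]{BlJ} H. Blum, M. Jonsson, \textit{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).

\bibitem[BLXZ]{BLXZ} H. Blum, Y. Liu, C. Xu, Z. Zhuang, \textit{The existence of the K\"ahler--Ricci soliton degeneration}, Forum Math. Pi \textbf{11} (2023).

\bibitem[BC]{BC} S. Boucksom, H. Chen, \textit{Okounkov bodies of filtered linear series}, Compos. Math. \textbf{147} (2011).

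\bibitem[BHJ]{BHJ} S. Boucksom, T. Hisamoto, M. Jonsson, \textit{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier \textbf{67} (2017).

\bibitem[BoJ]{BoJ} S. Boucksom, M. Jonsson, \textit{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, arXiv:2509.15016.

\bibitem[CSW]{CSW} X. Chen, S. Sun, B. Wang, \textit{K\"ahler--Ricci flow, K\"ahler--Einstein metric, and K-stability}, Geom. Topol. \textbf{22} (2018).

\bibitem[Der]{Der} R. Dervan, \textit{Alpha invariants and K-stability for general polarizations of Fano varieties}, Int. Math. Res. Not. (2015).

\bibitem[DS]{DS} R. Dervan, G. Sz\'ekelyhidi, \textit{The K\"ahler--Ricci flow and optimal degenerations}, J. Differential Geom. \textbf{116} (2020).

\bibitem[FHX]{FHX} Y. Fang, J. Han, M. Xia, \textit{The envelope property for unibranch projective varieties}, arXiv:2611.26301.

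\bibitem[HL]{HL} J. Han, C. Li, \textit{Algebraic uniqueness of K\"ahler--Ricci flow limits and optimal degenerations of Fano varieties}, Geom. Topol. \textbf{28} (2024).

\bibitem[Ino1]{Ino1} E. Inoue, \textit{Constant $\mu$-scalar curvature K\"ahler metric -- formulation and foundational results}, J. Geom. Anal. \textbf{32} (2022).

\bibitem[Ino2]{Ino2} E. Inoue, \textit{Equivariant calculus on $\mu$-character and $\mu$K-stability of polarized schemes}, arXiv:2004.06393.

\bibitem[Ino3]{Ino3} E. Inoue, \textit{Entropies in $\mu$-framework of canonical metrics and K-stability, II}, arXiv:2202.12168.

\bibitem[Laz]{Laz} R. Lazarsfeld, \textit{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Li]{Li} C. Li, \textit{G-uniform stability and K\"ahler--Einstein metrics on Fano varieties}, Invent. Math. \textbf{227} (2022).

\bibitem[LWX]{LWX} C. Li, X. Wang, C. Xu, \textit{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. \textbf{34} (2021).

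\bibitem[LX]{LX} C. Li, C. Xu, \textit{Stability of valuations: higher rational rank}, Peking Math. J. \textbf{1} (2018).

\bibitem[LXZ]{LXZ} Y. Liu, C. Xu, Z. Zhuang, \textit{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. \textbf{196} (2022).

\bibitem[NC]{NC} \textit{Noncollapsed cscK surfaces and K-stability via special test configurations}, preprint, arXiv:2612.23416.

\bibitem[TZ]{TZ} G. Tian, K. Zhang, \textit{On the geometry of K-semistable manifolds}, arXiv:2612.01921.

\bibitem[Tru]{Tru} A. Trusiani, \textit{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, with an appendix by S. Boucksom, arXiv:2605.30063.

\bibitem[Wang]{Wang} L. Wang, \textit{Generalized optimal degenerations of Fano varieties}, arXiv:2409.15718.

\bibitem[Xu]{Xu} C. Xu, \textit{A minimizing valuation is quasi-monomial}, Ann. of Math. \textbf{191} (2020).

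\bibitem[XZ]{XZ} C. Xu, Z. Zhuang, \textit{On positivity of the CM line bundle on K-moduli spaces}, Ann. of Math. \textbf{192} (2020).

\end{thebibliography}

\end{document}
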